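\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AC}{\operatorname{AC}}
\newcommand{\wrap}{\operatorname{wr}}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\Int}{\operatorname{Int}}

\title{A polynomial lower bound for the\\ asymptotic crossing number of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A satellite that runs $w$ times around a knot $K$ is expected to need about $w^2$ times as many crossings as $K$. Freedman and He expressed this by conjecturing that the asymptotic crossing number $\AC(K)$ equals the crossing number $c(K)$. Their lower bound for $\AC(K)$ depends only on the genus, so it need not grow with $c(K)$.

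We prove that every satellite of $K$ with wrapping number $w$ has crossing number at least $w^2\sqrt{c(K)}/C$, where $C$ is a universal constant. Hence $\AC(K)$ and $c(K)$ are polynomially equivalent. For diagrams whose width is at most a fixed multiple of $w$, we obtain the full expected order $w^2c(K)$. The proof extracts a small spine of the exterior of $K$ from a diagram of the satellite and then draws $K$ from the level sets of that spine.
\end{abstract}

\section{Introduction}

The \emph{crossing number} $c(L)$ of a link $L\subset S^3$ is the least number of crossings in a diagram of $L$. It is hard to bound from below, even when $L$ is built from a knot whose crossing number is known.

Let $K$ be a nontrivial knot and let $V$ be a solid torus with core $K$. The \emph{wrapping number} of a link $L\subset\Int V$ is the least number of points in which $L$ meets a meridian disc of $V$. We call $L$ a \emph{satellite} of $K$ if this number is positive. The wrapping number is at least the absolute value of the \emph{winding number}, which is the class of the oriented link in $H_1(V)\cong\mathbb Z$.

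Replacing $K$ by $w$ parallel strands gives a satellite with $w^2c(K)$ crossings. In their work on the energy of knotted magnetic fields, Freedman and He~\cite{FH} were led to ask whether a satellite can do better. In the formulation of Kirby's list~\cite[Problem 1.68]{Kirby}, the \emph{asymptotic crossing number} is
\[
\AC(K)=\inf\left\{\frac{c(L)}{d^2}\;\middle|\; L \text{ is a satellite knot of } K \text{ with winding number } d\geq1\right\},
\]
and their conjecture is that $\AC(K)=c(K)$. They proved that $\AC(K)\geq 2g(K)-1$, where $g$ is the genus. There are infinitely many knots of genus one, so this does not show that $\AC(K)$ grows with $c(K)$ at all.

\subsection{Contributions}

We show that $\AC(K)$ grows at least like a power of $c(K)$. The \emph{cutwidth} $\cw(G)$ of a multigraph $G$ is the least $\omega$ for which the vertices can be ordered so that at most $\omega$ edges leave each initial segment. We regard a link diagram as a $4$-valent plane multigraph. Throughout, $C$ denotes a universal constant whose value may change from one occurrence to the next.

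\begin{theorem}\label{thm:main}
Let $L$ be a satellite of a nontrivial knot $K$ with wrapping number $w$. If $L$ has a diagram with $n$ crossings and cutwidth at most $\omega$, where $\omega\geq1$, then
\[
c(K)\leq C\,\frac{n}{w^2}\left(\frac{\omega}{w}\right)^2 .
\]
\end{theorem}

Every diagram with $n$ crossings has cutwidth at most $C\sqrt n$ (Theorem~\ref{thm:cutwidth}). This gives a bound with no hypothesis on the diagram.

\begin{corollary}\label{cor:ac}
Every satellite $L$ of a nontrivial knot $K$ with wrapping number $w$ satisfies $c(L)\geq w^2\sqrt{c(K)}/C$. In particular,
\[
\frac{\sqrt{c(K)}}{C}\leq\AC(K)\leq c(K).
\]
\end{corollary}

A closed braid or plat diagram with $s$ strands has cutwidth at most $2s$, as one sees by ordering its crossings along the braid. For narrow diagrams we therefore obtain the conjectured order.

\begin{corollary}\label{cor:braid}
If a satellite of $K$ with wrapping number $w$ is drawn as a closed braid or a plat with at most $bw$ strands, then the diagram has at least $w^2c(K)/(Cb^2)$ crossings.
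\end{corollary}

\begin{remark}
The power $w^2$ in Corollary~\ref{cor:ac} is optimal. We do not prove that $\sqrt{c(K)}$ can be replaced by $c(K)$. Section~\ref{sec:discussion} locates the loss.
\end{remark}

\subsection{Work on Related Problems}

Lackenby~\cite{LackSat} proved that $c(L)\geq c(K)/10^{13}$ for every satellite knot $L$ of $K$. His bound does not grow with $w$, so it gives no lower bound for $\AC(K)$. Kalfagianni and McConkey~\cite{KM} obtained the factor $w^2$ for cables of adequate knots by means of the colored Jones polynomial. Ito~\cite{Ito} bounded the crossing number in terms of the genus and the braid index, and applied this to satellites. We know of no earlier lower bound for $\AC(K)$ by a power of $c(K)$ that holds for all knots.

Several ingredients of our proof come from earlier work. Lackenby~\cite{LackComp,LackSat} normalizes a surface in a cell structure built from the diagram and then ignores the regions between parallel sheets, and we follow him in this. The normalizing moves and the use of spines are classical; see Matveev~\cite{Matveev}. The separation of saddles into essential and inessential ones goes back to Schubert's theorem on bridge numbers and its proof by Schultens~\cite{Schultens}. King~\cite{King} bounded the crossing number of a link in the $1$-skeleton of a triangulated $3$-sphere, with a polynomial bound in the shellable case. Theorem~\ref{thm:draw} below is a result of the same kind.

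\subsection{Overview}

Write $m=n/w^2$. In Section~\ref{sec:coarse} we gather the crossings of $L$ into balls, each too simple to contain an essential curve of $\partial V$. Only $Cmw$ strands run between the balls.

In Section~\ref{sec:peel} we find a spine of the exterior of $K$ whose singular edges follow some of these strands. The remaining strands carry a graph in $V$ whose wrapping number has dropped by at most two. We can therefore repeat the construction $w/4$ times, and one of the resulting spines has at most $Cm$ singular edges.

This does not yet give a small diagram, because the singular edges may be braided arbitrarily inside the balls. In Section~\ref{sec:draw} we sweep the spine by planes. Its level graphs undergo only $Cm$ essential changes, however much braiding there is. Each level graph accounts for at most $k=C\omega/w$ strands of $K$, and each change can be drawn with $Ck^2$ crossings. Section~\ref{sec:proof} combines these estimates.

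\section{Notation and Preliminaries}

All objects are piecewise smooth and tame, and intersections are in general position. In particular, surfaces that cut a graph miss its vertices. We write $S^3=\R^3\cup\{\infty\}$ and denote height by $z$. Isotopies are ambient, so they carry $V$ along.

The symbol $V$ always denotes a solid torus whose core has the nontrivial knot type $K$. We put $T=\partial V$ and $E=S^3\setminus\Int V$. Since $K$ is nontrivial, $\pi_1T\to\pi_1E$ is injective. A circle in $T$ is \emph{essential} if it bounds no disc in $T$. A planar subsurface of $T$ with inessential boundary circles contains no essential circle.

\begin{definition}
The wrapping number $\wrap(Q)$ of a finite graph $Q\subset\Int V$ is the minimum of $|D\cap Q|$ over meridian discs $D$ of $V$ in general position with respect to $Q$.
\end{definition}

\begin{lemma}\label{lem:cap}
Let $V^\circ$ be obtained from $V$ by removing finitely many open balls whose closures are disjoint and lie in $\Int V\setminus Q$. Let $F$ be a connected planar surface properly embedded in $V^\circ$. If exactly one circle of $\partial F$ is essential in $T$, then this circle is a meridian and $|F\cap Q|\geq\wrap(Q)$.
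\end{lemma}

\begin{proof}
Cap the circles on the boundary spheres by disjoint discs in the balls. Cap the inessential circles on $T$, innermost first, by discs of $T$ pushed slightly into $V$. The result is a meridian disc that meets $Q$ only in $F\cap Q$.
\end{proof}

\begin{lemma}\label{lem:sphere}
Suppose a sphere $S\subset S^3$ meets $T$ in a family of circles that includes an essential circle $\gamma$. Then $\gamma$ is a meridian, and each of the two discs it bounds in $S$ meets $Q$ in at least $\wrap(Q)$ points.
\end{lemma}

\begin{proof}
In either disc choose an innermost essential circle $\gamma'$, possibly $\gamma$ itself. Cut the subdisc bounded by $\gamma'$ along $T$, and let $F$ be the piece adjacent to $\gamma'$. The other boundary circles of $F$ are inessential. If $F$ lay in $E$, then $\gamma'$ would be null-homotopic in $E$. So $F\subset V$ and Lemma~\ref{lem:cap} applies. The circle $\gamma$ is parallel in $T$ to the meridian $\gamma'$.
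\end{proof}

\begin{lemma}\label{lem:sweep}
Let $L\subset\R^3$ be a link with $\wrap(L)\geq w$, and let $t_0\geq-\infty$. If every plane $\{z=t\}$ with $t>t_0$ meets $L$ in fewer than $2w$ points, then no essential circle lies in $\{z>t_0\}$.
\end{lemma}

\begin{proof}
Suppose otherwise. After a small perturbation, $T\subset\R^3$ and $z|_T$ is a Morse function with distinct critical values. The surface $T_s=T\cap\{z\geq s\}$ then contains an essential circle for some generic $s>t_0$.

By Lemma~\ref{lem:sphere}, the boundary circles of $T_t$ are inessential for all generic $t>t_0$. Hence $T_s$ is not planar. As $t$ decreases to $s$, genus first appears when a band joins two boundary circles of one component of $T_t$. These circles are nonseparating in $T$, a contradiction.
\end{proof}

We use two consequences of the planar separator theorem.

\begin{theorem}[Djidjev and Vr\v{t}o~\cite{DV}]\label{thm:cutwidth}
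Every planar graph $G$ satisfies $\cw(G)\leq C\big(\sum_v\deg(v)^2\big)^{1/2}$.
\end{theorem}

The bound extends to planar multigraphs by deleting the loops and subdividing the other edges.

\begin{theorem}[Frederickson~\cite{Fred}]\label{thm:division}
Let $r$ exceed a universal constant. A planar graph with $N$ vertices is the union of at most $C(1+N/r)$ subgraphs such that each has at most $Cr$ vertices and shares at most $C\sqrt r$ of them with the others.
\end{theorem}

\section{Coarsening the Diagram}\label{sec:coarse}

We say that $L$ is \emph{carried} by a plane multigraph $G$ if there are disjoint balls $B_v$, each a thickened disc around a vertex $v$, outside of which $L$ consists of one strand along each edge of $G$. Nothing is assumed about $L$ inside the balls.

A compact set $B$ is \emph{light} if $g(B)$ contains no essential circle whenever $g$ is a homeomorphism of $S^3$ with $g(L)=L$. Under the hypotheses of Lemma~\ref{lem:sweep}, every compact subset of $\{z>t_0\}$ is light, since that lemma also applies to $g^{-1}(V)$.

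\begin{theorem}\label{thm:coarse}
Let $w$ exceed a universal constant. Suppose that $\wrap(L)\geq w$ and that $L$ has a diagram with $n$ crossings and cutwidth $\omega$. After an isotopy, $L$ is carried by a loopless plane multigraph $G$ such that every ball $B_v$ is light, $G$ has at most $Cn/w$ edges, every degree is at most $w$,and $\cw(G)\leq C\omega$.
\end{theorem}

\begin{proof}
The link is carried by its diagram $\mathcal D$. A circle without crossings can be shrunk into a light ball of its own, so we ignore such circles.

For a set $U$ of crossings, let $d(U)$ be the number of edges leaving $U$. A vertical isotopy raises the crossings in $U$ to heights $1,\dots,|U|$, in an order realizing the cutwidth of the induced graph $\mathcal D[U]$. Keep all edges monotone or horizontal. Then every plane at height at least $1/2$ meets $L$ in at most
\begin{equation}\label{eq:raise}
\cw(\mathcal D[U])+d(U)+C
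\end{equation}
points, after a small perturbation of the horizontal edges. Taking $U$ to be the set of all crossings, Lemma~\ref{lem:sweep} gives $\omega+C\geq2w$. With Theorem~\ref{thm:cutwidth} we obtain $w\leq\omega\leq C\sqrt n$.

\smallskip
\noindent\textbf{Step 1: Partitioning the crossings.}
Let $\rho=\lfloor\epsilon w\rfloor$, with $\epsilon$ a small universal constant. Cut an optimal ordering of $\mathcal D$ into at most $Cn/\omega^2$ consecutive batches of at most $\omega^2$ crossings. At most $2\omega$ edges leave a batch. Replace each of them by a pendant path with $\rho$ vertices. This gives a planar graph of maximum degree at most $4$ with at most $3\omega^2$ vertices.

Apply Theorem~\ref{thm:division} to this graph with $r=\rho^2$. We obtain at most $C\omega^2/\rho^2$ subgraphs. Each contains the roots of at most $C\rho$ pendant paths, because such a path either lies entirely in the subgraph or contains one of its shared vertices. Assign each crossing of the batch to one subgraph that contains it. An edge joining crossings assigned to different subgraphs has an endpoint shared by each of them. So each resulting part has at most $C\rho^2$ crossings, and at most $C\rho$ edges of $\mathcal D$ leave it.

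Call the connected components of the parts \emph{classes}. By Theorem~\ref{thm:cutwidth}, every class satisfies
\begin{equation}\label{eq:class}
\cw(\mathcal D[U])+d(U)\leq C\rho\leq w
\end{equation}
if $\epsilon$ is small enough. Summing over the classes of one batch gives $\sum d(U)\leq C\omega^2/\rho$ and $\sum d(U)^2\leq C\omega^2$.

Let $G$ be obtained by contracting a spanning tree in each class and deleting all loops. It has at most $Cn/w$ edges, and its degrees are at most $w$. By Theorem~\ref{thm:cutwidth}, the classes of one batch induce a subgraph of cutwidth at most $C\omega$. Concatenate these orderings. At any cut there are at most $2\omega$ edges between different batches, so $\cw(G)\leq C\omega$.

\smallskip
\noindent\textbf{Step 2: Realizing the contraction.}
We treat the classes one at a time. Raise a class $U$ as above. By \eqref{eq:raise} and \eqref{eq:class}, all compact subsets of $\{z>1/2\}$ are light. This remains true after any isotopy supported in that half-space.

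Use such an isotopy to place the crossings and internal edges of $U$ at height $1$, with the external edges leaving just below that height. Let the new vertex ball be a thin neighborhood of the crossing balls and the spanning tree. The remaining internal edges are disjoint arcs in the plane $\{z=1\}$, which meets nothing else of $L$ outside the ball. Pull them horizontally into the ball, innermost first. Finally, lower the ball to height $0$. It is light, and the balls constructed earlier remain light.
\end{proof}

\section{Extracting a Small Spine}\label{sec:peel}

A spine of a compact $3$-manifold is a polyhedron of which the manifold is a regular neighborhood. We seek a spine of $E$, possibly with some balls removed from $E$, whose singular edges are simple with respect to height.

\begin{definition}\label{def:hanging}
A \emph{hanging spine for $K$ with $e$ edges}, $e\geq1$, is a connected compact $2$-dimensional polyhedron $\Sigma\subset\R^3$ containing a graph $H$ with $e$ edges such that:
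\begin{enumerate}
\item the complement in $S^3$ of an open regular neighborhood of $\Sigma$ consists of a solid torus $V$ with core $K$ and possibly some balls;
\item $\Sigma\setminus H$ is a surface without boundary, three sheets meet along each edge of $H$, and near each vertex of $H$ the polyhedron $\Sigma$ is a cone on a connected trivalent graph;
\item each edge of $H$ descends strictly from both ends to a single minimum.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:spine}
Let $w$ be a positive multiple of $4$ with $\wrap(L)\geq w$. Suppose $L$ is carried by a loopless plane multigraph $G$ with $N$ edges, degrees at most $w$, and light vertex balls. Then $K$ has a hanging spine with at most $4N/w$ edges whose solid torus contains a graph $Q$ with $\wrap(Q)\geq w/2$ that meets every horizontal plane in at most $4\cw(G)$ points.
\end{theorem}

The proof occupies the rest of this section.

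\subsection{Tightening the Torus}

Add vertices and edges to $G$ to make it a $2$-connected loopless plane multigraph with at least three vertices. The new vertices and edges carry no strands. A ball disjoint from $L$ can be moved above all of $L$ by a homeomorphism preserving $L$, so the new vertex balls are light. The dual graph divides the sphere of the diagram into closed discs.

Remove from $S^3$ two small open balls that miss $T\cup L$, one around each pole of the projection. Identify the remainder with $W=S^2\times[0,1]$. We call the products of $[0,1]$ with the faces, edges and vertices of the dual graph \emph{cells}, \emph{walls} and \emph{posts}, respectively.

A wall is \emph{active} if $L$ crosses it. There are $N$ active walls, and each cell has at most $w$ of them. Each cell lies in the image of a vertex ball under a homeomorphism preserving $L$, so no cell contains an essential circle.

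\begin{definition}
A pair $(V,Q)$, with $T\cup Q\subset\Int W$ in general position, is \emph{admissible} if:
\begin{enumerate}
\item $Q$ misses the posts and crosses only active walls, each at most once;
\item $\wrap(Q)>w/2$;
\item $T$ meets every cell in a planar surface.
\end{enumerate}
We write $A(Q)$ for the set of walls crossed by $Q$, and likewise for other graphs.
\end{definition}

The pair $(V,L)$ is admissible. For any admissible pair, the boundary sphere of a cell meets $Q$ in at most $w<2\wrap(Q)$ points. By Lemma~\ref{lem:sphere} and planarity, no cell contains an essential circle.

When $T$ meets a wall only in arcs, these arcs cut the wall into discs, which we call \emph{regions}. For a region $R$, let $\ell(R)\geq1$ be the number of intervals in which it meets the posts. A wall with $p$ arcs has $p+1$ regions and $2p+2$ such intervals. Therefore
\begin{equation}\label{eq:wall}
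\sum_{R\subset f}\big(\ell(R)-2\big)=0\qquad\text{for every wall } f .
\end{equation}

\begin{definition}
An admissible pair is \emph{tight} if $T$ meets each wall in arcs and each cell in discs, and if every region with $\ell(R)=1$ meets $Q$.
\end{definition}

\begin{lemma}\label{lem:tight}
Every admissible pair can be isotoped to a tight pair without enlarging $A(Q)$.
\end{lemma}

\begin{proof}
Among the isotopic admissible pairs that use no new walls, minimize first the number of points of $T$ on posts and then the number of circles of $T$ in walls.

Let $D$ be either an innermost disc bounded by such a circle, or a compressing disc, inside a cell, for the part of $T$ in that cell. Its boundary is inessential, so it bounds a disc $D'\subset T$. The sphere $D\cup D'$ bounds a ball $Z$ whose interior misses $T$. Push $Z$ through $D$ into a thin collar on the other side of $D$, carrying $Q\cap Z$ with it.

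This replaces $D'$ by a disc parallel to $D$. It creates no intersections of $T$ or $Q$ with walls or posts. Within each cell, $T$ changes only by deleting parts and capping a circle, so the new pair is admissible.

In the first case the move removes a circle from a wall. Hence there are no such circles. In the second case $D'$ leaves the cell, so it contains a circle on the boundary of the cell. That circle must meet a post, and the move lowers the first count. Thus the part of $T$ in each cell is incompressible, and so it consists of discs.

Finally, suppose that $\ell(R)=1$ and $R$ misses $Q$. Push $T$ across $R$ and past the adjacent post, removing two points from that post. In each cell, $T$ either keeps its homeomorphism type or gains one band. Discs with one band attached form a planar surface, so the pair stays admissible. This contradicts minimality.
\end{proof}

\subsection{Peeling Off a Spine}

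Let $(V,Q)$ be tight, and let $M$ be either $V\cap W$ or $E\cap W$. The posts, walls and cells meet $M$ in intervals, regions and balls. Choose a center in each of these. Join the center of each region to the centers of its intervals. This draws a connected graph on the boundary of each ball, and we cone that graph to the center of the ball.

The result is a spine of $M$, denoted $\Sigma_V$ or $\Sigma_E$. It has one vertex in each ball, one edge through each region, and one $2$-cell across each interval. Exactly $\ell(R)$ sheets meet along the edge through $R$.

Put $a(R)=|Q\cap R|$ and
\[
a'(R)=a(R)+\ell(R)-2 .
\]
Tightness gives $a'(R)\geq0$, and \eqref{eq:wall} gives $\sum_{R\subset f}a'(R)=|Q\cap f|\leq1$. So every wall in $A(Q)$ has exactly one region with $a'(R)=1$, and $a'$ vanishes on all other regions. Let $Q'\subset\Sigma_V$ and $H\subset\Sigma_E$ be the graphs formed by the edges through the regions with $a'(R)=1$. Then
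\begin{equation}\label{eq:split}
A(Q)=A(Q')\sqcup A(H).
\end{equation}

A region in $E$ has $a(R)=0$. It therefore has $\ell(R)=3$ if it meets $H$ and $\ell(R)=2$ otherwise. It follows that $(\Sigma_E,H)$ satisfies the first two conditions of Definition~\ref{def:hanging}. The graph $H$ is nonempty. Otherwise $\Sigma_E$ would be a closed surface in $S^3$, and its neighborhood could not have exactly one boundary torus.

\begin{lemma}\label{lem:peel}
$\wrap(Q')\geq\wrap(Q)-2$.
\end{lemma}

\begin{proof}
Let $D$ be a meridian disc realizing $\wrap(Q')$, in general position with respect to $\Sigma_V$. Take a thin regular neighborhood $M'$ of $\Sigma_V$, so that $D\cap M'$ is a regular neighborhood in $D$ of the graph $D\cap\Sigma_V$. The boundary torus $T'$ of $M'$ is parallel to $T$.

The disc $D$ meets the core algebraically once, so $D\cap T'$ includes a circle essential in $T'$. Choose one that is innermost in $D$. Cut its subdisc along $\partial M'$, and let $F$ be the piece adjacent to the chosen circle. Since $\pi_1T'$ injects into the collar between $T$ and $T'$, we have $F\subset M'$. Thus $F$ is the neighborhood of a component $\tau$ of $D\cap\Sigma_V$.

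Let $x(R)$ be the number of times $\tau$ meets the edge through a region $R\subset V$. Each such point has valence $\ell(R)$ in $\tau$. As $\tau$ is connected,
\begin{equation}\label{eq:euler}
\sum_{R\subset V}x(R)\big(\ell(R)-2\big)=-2\chi(\tau)\geq-2 .
\end{equation}

Identify $M'$ with $V\cap W$, handle by handle. In $V\cap W$ we take the $2$-handles to be thin neighborhoods of the intervals and the $1$-handles to be thin slabs around the regions. The surface $F$ misses the $0$-handles and meets the $1$-handle of $R$ in $x(R)$ cross sections. The graph $Q$ misses the $2$-handles and crosses that $1$-handle in $a(R)$ straight arcs. Hence $|F\cap Q|=\sum a(R)x(R)$. By Lemma~\ref{lem:cap} and \eqref{eq:euler},
\[
\wrap(Q)\leq\sum_{R\subset V} a(R)x(R)\leq\sum_{R\subset V} a'(R)x(R)+2\leq|D\cap Q'|+2 . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spine}}

Start with $(V,L)$. Tighten the pair, replace $Q$ by $Q'$, and repeat. After $i$ rounds, Lemma~\ref{lem:peel} gives $\wrap(Q)\geq w-2i$. The pair is therefore admissible for $i<w/4$, and we can carry out $w/4$ rounds.

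By \eqref{eq:split}, the sets $A(H)$ from different rounds are disjoint sets of active walls. So in some round $H$ has at most $4N/w$ edges. Fix this round. We have $\wrap(Q')\geq w/2$, and it remains to position the graph $J=H\sqcup Q'$.

By \eqref{eq:split}, $J$ crosses only active walls, each at most once. In a cell, $J$ consists of stars, at most one in each ball cut off by $T$. Each such ball meets the boundary of the cell in a connected surface containing the ends of its star. The star is a cone, so it is parallel into that surface. Consequently, the part of $J$ in the cell is parallel to a forest of disjoint stars on the boundary sphere.

Number the vertices of $G$ by $h(v)=1,2,\dots$ in an order realizing $\cw(G)$. Shrink each cell to a small box and raise the box of $v$ to height $h(v)$. Let all strands leave through the bottom faces. A strand from $u$ to $v$, with $h(u)<h(v)$, descends to height $h(u)-1/2$ and then rises to $v$. The strands have disjoint projections, so these adjustments are an isotopy.

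On the boundary of each box, isotope the forest into the bottom face while fixing its ends. Now lift the center of each star slightly into the box, with its legs rising monotonically. Each edge of $J$ then descends from both ends to a single minimum.

If $i$ is an integer nearest to $t$, the plane $\{z=t\}$ meets only edges with $h(u)\leq i\leq h(v)$. There are at most $2\cw(G)$ such edges, and each is met at most twice. A final small perturbation moves $\Sigma_E$ off $\infty$. Then $\Sigma_E$ and $Q'$ have the required properties.\qed

\section{Drawing a Knot from a Spine}\label{sec:draw}

Definition~\ref{def:hanging} allows the edges of $H$ to be braided arbitrarily and the sheets to have any number of critical points. Neither affects the following bound.

\begin{theorem}\label{thm:draw}
Let $\Sigma$ be a hanging spine for $K$ with $e$ edges. Suppose its solid torus contains a graph $Q\subset\R^3$ with $\wrap(Q)>0$ that meets every horizontal plane in at most $k\wrap(Q)$ points. Then $c(K)\leq24\,e\,k^2$.
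\end{theorem}

We cut $S^3$ along spheres meeting $K$ in at most $k$ points, draw $K$ in each piece, and join the drawings.

\subsection{Counting the Essential Saddles}

Add the minimum of each edge of $H$ as a vertex of degree $2$. After an isotopy preserving $H\cup Q$, we may assume the following.
\begin{enumerate}
\item Along each open edge, $\Sigma$ is locally a horizontal tripod times an interval.
\item Each vertex is a strict local extremum of $z|_\Sigma$, and nearby level sets on one side of it are copies of its link.
\item The function $z$ is Morse on $\Sigma\setminus H$. The vertices and critical points of $\Sigma\cup Q$ have distinct heights.
\end{enumerate}
For the second item, view the link as a graph on a small sphere around the vertex. Its trivalent points lie in one open hemisphere, upper or lower. An isotopy fixing these points moves the whole link into that hemisphere. Perform this isotopy in a spherical shell and cone off inside it.

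Choose regular heights, one between each two consecutive critical heights of $\Sigma$. A \emph{track} is a component of the level set of $\Sigma$ at one of these heights. It is \emph{trivial} if it is a circle that bounds a disc in $\Sigma\setminus H$. Such a disc contains no nontrivial track. Two such discs are nested or disjoint, because $\Sigma$ is connected and $H\neq\emptyset$.

Cut $\Sigma$ along the nontrivial tracks only.

\begin{lemma}\label{lem:pieces}
Each resulting piece is one of the following:
\begin{enumerate}
\item a cone on the link of a vertex;
\item a polyhedron homeomorphic to $\tau\times[0,1]$, whose two ends are tracks;
\item a component of the part of $\Sigma$ between consecutive chosen heights that contains one saddle and has no trivial boundary track.
\end{enumerate}
There are at most $4e$ pieces of the third kind.
\end{lemma}

\begin{proof}
Remove from a piece $Z$ the maximal discs bounded by trivial tracks. What remains is a component $Z_0$ of the part of $\Sigma$ between consecutive chosen heights, and $Z_0$ lies in no such disc. If $Z_0$ contains no saddle, it is a cone at a vertex or a product over a nontrivial track, and $Z=Z_0$.

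Suppose $Z_0$ contains a saddle and has a trivial boundary track. By symmetry, say this track is at the lower height. The saddle attaches a band to the lower tracks. If only one foot of the band lies on the trivial circle, then the band and the disc merely add a bump to the product over the other lower track. If both feet lie on it, then the disc and the band form an annulus, since a band move on a plane circle yields two circles. In both cases $Z$ is a product. This proves the classification.

Let $\partial Z$ be the union of the boundary tracks of $Z$. Then
\[
\sum_Z\Big(\chi(Z)-\tfrac12\chi(\partial Z)\Big)=\chi(\Sigma)\geq0,
\]
because the boundary of a neighborhood of $\Sigma$ consists of a torus and spheres. A product contributes $0$, and a piece of the third kind contributes $-1$. The link of a vertex of degree $d$ has Euler characteristic $-d/2$, so its cone contributes $1+d/4$.

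The $e$ added vertices contribute $3e/2$ in total. There are at most $2e$ original vertices and their degrees sum to $2e$, so they contribute at most $5e/2$. The bound follows.
\end{proof}

Cut each piece of the third kind once more, at the height of its saddle. The new \emph{critical track} has one $4$-valent vertex, and we call the two resulting pieces \emph{half-saddles}. There are at most $8e$ half-saddles. From now on, ``track'' means a nontrivial or critical track.

\subsection{Completing the Tracks to Spheres}

Let $M$ be a thin regular neighborhood of $\Sigma$, compatible with the finitely many planes containing tracks. Take $V$ to be its complementary solid torus. For a track $\tau$, let $F_\tau$ be the component containing $\tau$ of the intersection of $M$ with the plane of $\tau$. It is a connected planar surface with spine $\tau$.

The boundary circles of $F_\tau$ bound disjoint discs in the compactified plane. By Lemma~\ref{lem:sphere}, at most $k$ of these circles are essential in $T$, and those are meridians.

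The surfaces $F_\tau$ cut $M$ into neighborhoods of the pieces. The neighborhood of a cone is a ball meeting $\partial M$ in discs. The neighborhood of a product is $F_\tau\times[0,1]$. The neighborhood of a half-saddle is $F\times[0,1]$, where $F\times\{1\}$ is the surface of the critical track. At its other end, one band $b\subset F\times\{0\}$ lies in $\partial M$, and the rest of $F\times\{0\}$ consists of the surfaces of the one or two regular tracks. In particular, $\partial M$ is cut into discs, annuli and pairs of pants.

Span all boundary circles of all the $F_\tau$ by disjoint discs in $S^3\setminus\Int M$, which we call \emph{caps}. The caps need not be horizontal. They complete the surfaces $F_\tau$ to disjoint spheres $S_\tau$, with one cap in each face of $\tau$.

The caps cut $S^3\setminus\Int M$ into handlebodies. Each of these is bounded by a capped planar surface, so it is a ball. Adjacency of the balls in $V$ defines a graph with a single cycle, whose edges are the meridian caps. In each ball on this cycle, join the centers of the two meridian caps by an unknotted arc. The union of these arcs is a core of $V$, and we take it as $K$. Thus $S_\tau$ has at most $k$ \emph{punctures} by $K$, with at most one in each face of $\tau$.

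The spheres cut $S^3$ into \emph{blocks}, one for each piece. Every sphere separates $S^3$, so the blocks are arranged in a tree. A cone block is a ball missing $K$. A product block is $S_\tau\times[0,1]$, with $K$ vertical and with the same track at both ends.

To describe a half-saddle block, let $S$ be its critical sphere and let $\sigma$ be the union of its regular tracks. In $S$ we may draw a graph $\sigma\cup\beta$, where the edge $\beta$ runs through the band $b$. Collapsing $\beta$ gives the critical track. A pair of pants in $\partial M$ has zero or two meridian boundary circles, so there are the following two models.

\begin{description}
\item[Case (a): $\beta$ does not separate $\sigma\cup\beta$.]
Two different faces border $\beta$, and they merge into one face of $\sigma$. The block is $S\times[0,1]$. If at most one of these two faces is punctured, then $K$ is vertical. If both are punctured, then $K$ consists of vertical arcs and one arc parallel to an arc of $S$ that joins the two punctures within the merged face.

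\item[Case (b): $\beta$ separates $\sigma\cup\beta$.]
One face $\Phi$ borders both sides of $\beta$. The block is $S\times[0,1]$ with a $2$-handle attached at level $0$, along a circle $\delta\subset\Phi\cup\beta$ that crosses $\beta$ once. If $\Phi$ is punctured, then $K$ is vertical, provided $\delta$ passes on the appropriate side of the puncture. Otherwise $K$ consists of vertical arcs and possibly the cocore of the $2$-handle.
\end{description}

To verify the models, add the cylinders over the caps to $F\times[0,1]$, which gives $S\times[0,1]$. What remains of the block is a ball, attached along the union of $b$ and the adjacent caps at level $0$. This union is a disc in Case (a) and an annulus in Case (b). The arcs described are unknotted in the balls cut out by the caps, as required.

\subsection{Bounding the Cost of a Change of Frame}

An \emph{equator} of a punctured sphere is a simple closed curve through all the punctures. A \emph{chart} of a block $X$ is a connected planar surface, properly embedded in $X$, that meets each boundary sphere in one equator and contains $K\cap X$ except at finitely many standard crossings. Equators that are isotopic relative to the punctures can be matched in a collar without adding crossings.

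The tracks supply a restricted family of equators.

\begin{definition}
Let $\tau$ be a connected graph on a punctured sphere, missing the punctures, with at most one puncture in each face. A \emph{frame} of $\tau$ is obtained as follows. Delete short open arcs from the edges of $\tau$, called \emph{gaps}, so that a tree remains. Then join each puncture to this tree by a \emph{spoke} whose interior lies in the face of the puncture. The equator of the frame is the boundary of a thin disc around it that has the punctures on its boundary.

A \emph{move} either replaces one spoke, or closes one gap and opens another on the resulting cycle.
\end{definition}

Deleting a branch without punctures does not change the equator of a frame up to isotopy. Neither does collapsing an edge that is not a spoke.

\begin{lemma}\label{lem:move}
Suppose $S$ has at most $k$ punctures and two frames on $S$ differ by a move. Then $S\times[0,1]$, with vertical strands, has a chart with at most $k^2$ crossings whose boundary circles are the two equators.
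\end{lemma}

\begin{proof}
Say that two equators differ by a \emph{shift} if one is obtained from the other by detaching a puncture into one hemisphere and reattaching it from the same hemisphere. A shift is drawn by passing one strand over, or under, some of the others. It costs at most $k$ crossings. Replacing a spoke is a shift.

For the other move, close the gap. A thin neighborhood of the resulting graph is an annulus with the punctures on its boundary. The two equators bound the discs obtained by cutting this annulus along two disjoint spanning arcs. Slide one arc to the other. Each end travels less than once around a boundary circle, so each puncture is passed at most once. Passing a puncture changes the equator by a shift. The total cost is at most $k^2$.
\end{proof}

\begin{lemma}\label{lem:extend}
Given a frame of the track on one boundary sphere of a block, there are frames on the other boundary spheres and a chart bounded by the equators of these frames. The chart has at most $3k^2$ crossings if the block is a half-saddle, and no crossings otherwise.
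\end{lemma}

\begin{proof}
In a cone block, span the equator by a disc. In a product block, take the product of the equator with the interval and carry the frame across.

For a half-saddle, frames of the critical track correspond to frames of $\sigma\cup\beta$ with no gap or spoke on $\beta$. Corresponding frames have the same equator. We describe families of frames that bound a chart without crossings, and we check that at most three moves are needed to pass through such a family in either direction. Lemma~\ref{lem:move} then gives the bound.

\smallskip
\noindent\textbf{Case (a), with $K$ vertical.}
A frame of $\sigma\cup\beta$ with a gap on $\beta$ and no spoke on $\beta$ gives a frame of $\sigma$ with the same equator. Use the product chart. Passing between such a frame and a frame of the critical track takes one gap move. If a frame of $\sigma$ is given, we first move the spoke of the merged face, if there is one, off $\beta$.

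\smallskip
\noindent\textbf{Case (a), with both faces punctured.}
Take a frame with a gap on $\beta$, and let the spokes of the two faces end at the same end of this gap. The two punctures are then consecutive on the equator $\gamma$. The arc of $\gamma$ between them is parallel to the nonvertical arc of $K$, so $\gamma\times[0,1]$ is a chart without crossings.

At level $0$ its boundary is the equator of the frame of $\sigma$ obtained by deleting these two spokes and the remains of $\beta$. Every frame of $\sigma$ arises in this way. Passing to or from a frame of the critical track takes one gap move and two spoke moves.

\smallskip
\noindent\textbf{Case (b).}
Take a frame with no spoke on $\beta$ in which the spoke of $\Phi$, if there is one, misses $\delta$. Its equator $\gamma$ crosses $\delta$ exactly twice. The union of $\gamma\times[0,1]$ and a band through the $2$-handle containing its cocore is a chart without crossings.

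Its other two boundary circles are the equators of the two halves of the frame. If $K$ contains the cocore, the halves of $\beta$ serve as the spokes of the new punctures. Otherwise they are deleted. A given frame on any of the three spheres is brought to this form by at most one spoke move. If the given sphere is a regular one, we choose the frame on the other regular sphere to have this form as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:draw}}

Choose a frame on the boundary of one cone block. Apply Lemma~\ref{lem:extend} repeatedly, moving outward through the tree of blocks. The charts are connected planar surfaces, glued along single circles in the pattern of a tree. Their union is therefore an embedded sphere. It contains $K$ except at standard crossings, so by the Schoenflies theorem it gives a diagram of $K$. There are at most $8e$ half-saddles, and each contributes at most $3k^2$ crossings.\qed

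\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $L$ by $j$ parallel copies drawn in the plane of its diagram. The new link has wrapping number at least $jw$, and its diagram has $j^2n$ crossings. Each old crossing becomes a $j\times j$ grid. Listing these grids in the old order, row by row, gives cutwidth at most $j\omega+5j+1\leq7j\omega$.

The asserted bound changes only by a universal factor under this replacement. We may therefore assume that $\wrap(L)\geq w$, where $w$ is a multiple of $4$ that is large enough for Theorem~\ref{thm:coarse}.

That theorem gives a graph $G$ with at most $Cn/w$ edges and $\cw(G)\leq C\omega$. Theorem~\ref{thm:spine} then gives a hanging spine and a graph $Q$ that satisfy the hypotheses of Theorem~\ref{thm:draw} with
\[
e\leq\frac{Cn}{w^2}\qquad\text{and}\qquad k=\frac{8\cw(G)}{w}\leq\frac{C\omega}{w}.
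\]
Hence $c(K)\leq24\,ek^2\leq Cn\omega^2/w^4$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ac} and~\ref{cor:braid}]
A satellite is not an unlink, because its exterior contains an incompressible torus. So $c(L)\geq1$. Apply Theorem~\ref{thm:main} to a minimal diagram with $\omega=C\sqrt{c(L)}$. This gives $c(K)\leq C\big(c(L)/w^2\big)^2$.

The lower bound on $\AC(K)$ follows because $w\geq d$. The upper bound comes from $L=K$. For Corollary~\ref{cor:braid}, take $\omega=2bw$.
\end{proof}

\section{Discussion}\label{sec:discussion}

With $m=c(L)/w^2$, the spine of Section~\ref{sec:peel} has at most $Cm$ singular edges, which is the order that the conjecture of Freedman and He predicts. The loss occurs in Lemma~\ref{lem:move}. There we allow every essential saddle to twist all $k\leq C\sqrt m$ strands of a level sphere.

One expects a full twist of $k$ strands of $K$ to require about $k^2w^2$ crossings in $L$, and then only a few saddles could be this expensive. Our argument does not detect this, since Section~\ref{sec:peel} counts strands of $L$ and not pairs of strands. Can the two counts be combined to show that $\AC(K)\geq c(K)/C$? By Theorem~\ref{thm:main}, a sequence of counterexamples would need diagrams whose cutwidth is unbounded relative to the wrapping number.

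\end{document}
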